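\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{basic}{Basic Properties}
\newtheorem*{notation}{Notation}
\newtheorem*{cl}{Claim}

\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\taub}{\tau^{\mathrm{bir}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\lct}{lct}
\numberwithin{equation}{section}

\begin{document}

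\title{Multiplier ideals as test ideals\\ on a birational model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 13A35, 14B05; Secondary 14F18, 13A18}
\keywords{Multiplier ideal, test ideal, Kawamata log terminal, strongly F-regular, valuation}

\begin{abstract}
Takagi \cite{Ta} proved that the multiplier ideal of a pair coincides with its test ideal after reduction to characteristic $p\gg0$. We prove a version which holds for every pair in a fixed characteristic $p>0$: after an arbitrarily small perturbation, the multiplier ideal is the direct image of the test ideal of a crepant birational model. Resolution of singularities is not assumed. As a corollary, a pair is uniformly klt if and only if some crepant model of it is sub-strongly F-regular.
\end{abstract}

\maketitle
\markboth{MULTIPLIER IDEALS AS TEST IDEALS}{MULTIPLIER IDEALS AS TEST IDEALS}

\section*{Introduction}
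Let $X$ be a normal variety over an algebraically closed field of characteristic $p>0$, and $\Delta$ a $\mQ$-Weil divisor such that $K_X+\Delta$ is $\mQ$-Cartier. The singularities of $(X,\Delta)$ are measured by the test ideal $\tau(X,\Delta)$, which comes from tight closure, and by the multiplier ideal $\cJ(X,\Delta)$, which comes from discrepancies. Extending results of Hara \cite{Ha} and Smith \cite{Sm}, Takagi \cite{Ta} proved that $\tau(X,\Delta)\subseteq\cJ(X,\Delta)$, and that equality holds for the reduction modulo $p\gg0$ of a pair in characteristic zero.

When $p$ is fixed, two difficulties appear. The equality fails already for plane curves. Moreover, log resolutions are not known to exist in dimension at least four, so the multiplier ideal has to be defined by infinitely many conditions, one for each divisor over $X$. It is then not clear that it commutes with localization.

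In this paper we treat both difficulties by taking test ideals on birational models of $X$. Their direct images increase with the model, and we identify the limit. The answer is the perturbed multiplier ideal $\cJ_+$, which is the union of the ideals $\cJ(X,\Delta+\epsilon H)$ for $\epsilon>0$ and a sufficiently large divisor $H$ (Definition \ref{def:J} and Remark \ref{rem:onec}). It equals $\cJ$ whenever a log resolution exists.

\renewcommand{\themainthm}{\ref{thm:main}}
\begin{mainthm}
There is a projective birational morphism $\pi:Y\to X$ from a normal variety with the following property. Put $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. If $R$ is the ring of an affine open subset of $X$ or the local ring of any point of $X$, then
$$\pi_*\tau(Y,\Delta_Y)\otimes R=\cJ_+(R,\Delta).$$
The same holds for every model dominating $Y$.
\end{mainthm}

In particular the ideals $\cJ_+(R,\Delta)$ form a coherent sheaf. We also obtain a form of the correspondence between klt and strongly F-regular pairs \cite[Corollary 3.4]{Ta} which needs no hypothesis on $p$. We call a pair \textit{uniformly klt} if it stays klt under every sufficiently small perturbation of the boundary.

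\renewcommand{\themaincor}{\ref{cor:klt}}
\begin{maincor}
The pair $(X,\Delta)$ is uniformly klt if and only if $(Y,\Delta_Y)$ is sub-strongly F-regular for some model $Y$. The set of points at whose local rings $(X,\Delta)$ is uniformly klt is open.
\end{maincor}

Similarly, the log canonical threshold is the supremum of the F-pure thresholds on birational models (Corollary \ref{cor:lct}).

If a log resolution exists, one can take it for $Y$. In general we work one valuation at a time. We use logarithmic forms $\dlog f_1\wedge\dots\wedge\dlog f_d$, which are fixed by the Cartier operator, in place of the coordinates on a resolution. The main step is to construct a divisor of small log discrepancy when no suitable form exists. For this we expand functions on a polydisc, specialize the center of the polydisc to a discretely valued field, and take the Gauss valuation.

The closest published work is that of Canton \cite{Ca}, who defined log discrepancies of arbitrary valuations through Frobenius and used them to study multiplier ideals in characteristic $p$, following the valuative method of Jonsson and Musta\c{t}\u{a} \cite{JM}. The function on valuations which we use is Temkin's K\"ahler seminorm \cite{Te}. The polydiscs are modelled on the generic discs of Dwork and Robba \cite{DR}. Taylor expansions along a separating transcendence basis were recently applied to F-splittings by Ajit and Apsley \cite{AA}. Our theorem can also be compared with that of Blickle, Schwede and Tucker \cite{BST}, who go in the opposite direction and express the test ideal as the trace of a multiplier-type ideal on an alteration.

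Our result falls short of the strongest statements one would like. We do not prove that $\cJ_+=\cJ$, or that every klt pair is uniformly klt. We can remove the perturbation only outside a countable set of exponents (Corollary \ref{cor:generic}). The questions of Hara and Watanabe \cite{HW} on log canonical pairs and on rings which are not $\mQ$-Gorenstein are not settled here either.

\section{Preliminaries}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $X$ is a normal variety over $k$ of dimension $d\geq1$, and $K$ is its function field. The letter $q$ stands for a power $p^e$. A \textit{pair} $(X,\Delta)$ consists of $X$ and a $\mQ$-Weil divisor $\Delta$, not necessarily effective, such that $K_X+\Delta$ is $\mQ$-Cartier.

\begin{notation}
A \textit{model} is a projective birational morphism $\pi:Y\to X$ with $Y$ normal. We fix a nonzero form $\omega\in\Omega^d_{K/k}$ and put $K_Y=\Div_Y(\omega)$ on every model. We write
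$$\Gamma=K_X+\Delta,\qquad \Delta_Y=\pi^*\Gamma-K_Y.$$
A \textit{ring of} $X$ is the ring of a nonempty affine open subset or the local ring of a point of $X$. If $R$ is such a ring and $\mathcal F$ is a coherent sheaf on $X$, then $\mathcal F\otimes R$ denotes the corresponding module of sections or stalk.
\end{notation}

\subsection{Test ideals of pairs}
A \textit{frame} is a separating transcendence basis $f=(f_1,\dots,f_d)$ of $K/k$, that is, a tuple with $df_1\wedge\dots\wedge df_d\neq0$. For a frame $f$, the monomials $f^\alpha$ with $0\leq\alpha_i<q$ form a basis of $K$ over $K^q$. We define $L(f)\in K^\times$ by
$$\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_d}{f_d}=L(f)\,\omega.$$

Let $C$ be the Cartier operator on $\Omega^d_{K/k}$, and define $\Phi:K\to K$ by $C(y\omega)=\Phi(y)\omega$. It is additive and satisfies $\Phi(y^pz)=y\Phi(z)$. For every frame $f$ we have
\begin{equation}\label{eq:cartier}
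\Phi\Bigl(L(f)\sum_{0\leq\alpha_i<p}y_\alpha^pf^\alpha\Bigr)=L(f)\,y_0.
\end{equation}
See \cite[Section 1.3]{BK}. In particular $\Phi(L(f))=L(f)$.

\begin{defn}
Let $R$ be a ring of $X$. An $R$-submodule $I\subseteq K$ is \textit{stable} for $(X,\Delta)$ if $\Phi^e(aI)\subseteq I$ for all $e\geq1$ and all $a\in K^\times$ such that $\Div(a)\geq(q-1)\Gamma$ on $\Spec R$. The \textit{test ideal} $\tau(R,\Delta)$ is the smallest nonzero stable submodule of $K$.
\end{defn}

\begin{rem}
Suppose that $\Delta$ is effective. By duality, the maps $\Phi^e(a\,\cdot)$ above are the nonzero elements of $\mathrm{Hom}_R(R(\lceil(q-1)\Delta\rceil)^{1/q},R)$. There is a smallest nonzero ideal preserved by these maps, namely the big test ideal, and its formation commutes with localization (see \cite{Sc}, \cite{ST}). It is the ideal $\tau(R,\Delta)$ of \cite{Ta}, by \cite[Theorem 2.8]{Ta}. It is also smallest among the nonzero stable submodules of $K$, because we may intersect these with $R$.

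For $b\in K^\times$, a module $I$ is stable for $\Delta$ if and only if $bI$ is stable for $\Delta+\Div(b)$. This reduces the general case to the effective one.
\end{rem}

\begin{basic}\mbox{}
\begin{enumerate}
\item[(i)] The modules $\tau(R,\Delta)$ are the sections and stalks of a coherent fractional ideal sheaf $\tau(X,\Delta)$.
\item[(ii)] If $R$ is regular and $\Delta=0$ on $\Spec R$, then $\tau(R,\Delta)=R$.
\end{enumerate}
\end{basic}

We say that $(X,\Delta)$ is \textit{sub-strongly F-regular} if $\cO_X\subseteq\tau(X,\Delta)$. For effective $\Delta$ this is strong F-regularity \cite[Corollary 2.10]{Ta}.

\subsection{Birational geometry}
A \textit{valuation} means a real valuation of $K$ which is trivial on $k$. It is \textit{over} $R$ if it is nonnegative on $R$. It is \textit{divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on a normal variety with function field $K$. By a lemma of Zariski \cite[Lemma 2.45]{KM}, these are the discrete valuations whose residue field has transcendence degree $d-1$, and if such a valuation has a center on $X$, then $E$ can be found on a model. If $r\Gamma=\Div(h)$ near the center of $v$, we put $v(\Gamma)=v(h)/r$.

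\begin{defn}[\textup{cf. \cite{Te}}]
For a valuation $v$ with a center on $X$, put
$$A_\omega(v)=\sup_f\bigl(-v(L(f))\bigr)\in\mR\cup\{\infty\},\qquad A(v)=A_\omega(v)-v(\Gamma),$$
where $f$ runs through all frames.
\end{defn}

\begin{lem}\label{lem:div}
Let $E$ be a prime divisor on a model $Y$, and let $v=\ord_E$.
\begin{enumerate}
\item $A_\omega(v)=1+\ord_E(\omega)$. Thus $A(v)=1-\ord_E(\Delta_Y)$ is the log discrepancy of $E$.
\item For all $y\in K$, we have $v(\Phi^e(y))+A_\omega(v)\geq\frac1q\bigl(v(y)+A_\omega(v)\bigr)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $x_1$ be a uniformizer of $\cO_{Y,E}$, and let $x_2,\dots,x_d$ be units lifting a separating transcendence basis of the residue field. For $y\in K^\times$, the form $dy/y$ is an $\cO_{Y,E}$-linear combination of the forms $dx_i/x_i$. Hence the supremum defining $A_\omega(v)$ is attained at the frame $x$, which gives (1).

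For (2), write $y/L(x)=\sum y_\alpha^px^\alpha$ with $0\leq\alpha_i<p$. Terms with different $\alpha_1$ have different values modulo $p$, and the residues of $x_2,\dots,x_d$ form a $p$-basis of the residue field. So no cancellation occurs among the terms of least value, and $p\,v(y_0)\geq v(y/L(x))$. By \eqref{eq:cartier} this is the assertion for $e=1$. The general case follows by iteration.
\end{proof}

\begin{defn}\label{def:J}
Let $R$ be a ring of $X$.
\begin{enumerate}
\item The \textit{multiplier ideal} $\cJ(R,\Delta)$ is the set of $g\in K$ such that $v(g)+A(v)>0$ for all divisorial valuations $v$ over $R$.
\item The \textit{perturbed multiplier ideal} $\cJ_+(R,\Delta)$ is the set of $g\in K$ with the following property: for each nonzero $c\in R$ there is $\epsilon>0$ such that
$$v(g)+A(v)\geq\epsilon\,v(c)$$
for all divisorial valuations $v$ over $R$.
\item $(R,\Delta)$ is \textit{klt} if $1\in\cJ(R,\Delta)$, and \textit{uniformly klt} if $1\in\cJ_+(R,\Delta)$. We use the same terms for $(X,\Delta)$ if they apply to all its local rings.
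\end{enumerate}
\end{defn}

A divisorial valuation over $R$ is positive on some nonzero element of $R$. Therefore
$$\cJ_+(R,\Delta)\subseteq\cJ(R,\Delta)\subseteq R(-\lfloor\Delta\rfloor).$$

\section{Birational test ideals}
In this section we study the sheaves $\pi_*\tau(Y,\Delta_Y)$. We show that there is a largest one, and we give a criterion for a function to belong to it.

\begin{lem}\label{lem:mono}
If $\mu:Y'\to Y$ is a morphism of models, then $\tau(Y,\Delta_Y)\subseteq\mu_*\tau(Y',\Delta_{Y'})$.
\end{lem}
\begin{proof}
Let $V\subseteq Y$ be an affine open subset. If $\Div(a)\geq(q-1)\pi^*\Gamma$ on $V$, the same inequality holds after pulling back to $\mu^{-1}(V)$, because both sides are $\mQ$-Cartier. Hence the nonzero module $H^0(\mu^{-1}(V),\tau(Y',\Delta_{Y'}))$ is stable for $(Y,\Delta_Y)$.
\end{proof}

The next proposition is a variant of \cite[Theorem 2.13]{Ta}.

\begin{prop}\label{prop:easy}
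For every model $\pi:Y\to X$ and every ring $R$ of $X$,
$$\pi_*\tau(Y,\Delta_Y)\otimes R\subseteq\cJ_+(R,\Delta).$$
\end{prop}
\begin{proof}
First let $B$ be the ring of an affine open subset of $Y$, and put $\tau=\tau(B,\Delta_Y)$. If $\Div(a)\geq(q-1)\pi^*\Gamma$ on $\Spec B$ and $v$ is divisorial over $B$, then Lemma \ref{lem:div} gives
\begin{equation}\label{eq:contract}
v(\Phi^e(ay))+A(v)\geq\tfrac1q\bigl(v(y)+A(v)\bigr).
\end{equation}
So the module of all $y$ with $v(y)+A(v)\geq0$ for every such $v$ is stable. It contains $bL(f)$ whenever $\Div(b)\geq\pi^*\Gamma$ and $f$ is a frame. Hence it is nonzero, and it contains $\tau$.

Let $c\in B$ be nonzero. The sum of $c\tau$ and of all the modules $\Phi^e(ac\tau)$, with $e$ and $a$ as above, is a nonzero submodule of $\tau$. It is stable, since $\Phi^{e'}(a'\Phi^e(ay))=\Phi^{e+e'}(a'^qay)$. It therefore equals $\tau$. Each $g\in\tau$ lies in a finite partial sum, so \eqref{eq:contract} yields a $q$ such that $v(g)+A(v)\geq v(c)/q$ for all divisorial $v$ over $B$.

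Now let $g\in\pi_*\tau(Y,\Delta_Y)\otimes R$ and $0\neq c\in R$. Choose an affine open subset $U\subseteq X$ containing $\Spec R$ over which $g$ is a section and $c$ is regular. Cover $\pi^{-1}(U)$ by finitely many affine open subsets. Every valuation over $R$ has a center on one of them, so the assertion follows.
\end{proof}

Any two models are dominated by a third, and all the sheaves $\pi_*\tau(Y,\Delta_Y)$ lie in the coherent sheaf $\cO_X(-\lfloor\Delta\rfloor)$. By Lemma \ref{lem:mono} and the ascending chain condition, the following definition makes sense.

\begin{defn}
The \textit{birational test ideal} $\taub(X,\Delta)$ is the largest of the sheaves $\pi_*\tau(Y,\Delta_Y)$, where $Y$ runs through the models of $X$.
\end{defn}

\begin{expl}
Let $X=\Spec k[x,y]$ and $\Delta=\frac1p\Div(x^p+y^{p+1})$. Since $x^p+y^{p+1}\in(x^p,y^p)$, we have $\tau(X,\Delta)\subseteq(x,y)$. On the other hand, a toric log resolution $Y$ shows that the log canonical threshold of this curve is $\frac1p+\frac1{p+1}$. Thus $\tau(Y,\Delta_Y)=\cO_Y(-\lfloor\Delta_Y\rfloor)\supseteq\cO_Y$, and $\taub(X,\Delta)=\cO_X$. So blowing up is necessary in every characteristic.
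\end{expl}

The following lemma produces elements of the test ideal at a point of a model, however singular the point is.

\begin{lem}\label{lem:frame}
Let $y$ be a point of a model $Y$. Let $g\in K^\times$ and $0\neq c\in\cO_{Y,y}$ satisfy $cg\in\tau(Y,\Delta_Y)_y$. Suppose that, for some frame $f$ and some $n\geq1$,
$$n\bigl(\Div(g/L(f))-\pi^*\Gamma\bigr)\geq\Div(c)$$
near $y$. Then $g\in\tau(Y,\Delta_Y)_y$.
\end{lem}
\begin{proof}
Choose $q>n$ and put $a=(g/L(f))^{q-1}/c$. Since $\Div(c)\geq0$ near $y$, we have $\Div(a)\geq(q-1)\pi^*\Gamma$ there. Hence the test ideal contains
$$\Phi^e(a\cdot cg)=\Phi^e\bigl((g/L(f))^qL(f)\bigr)=g.\qedhere$$
\end{proof}

\begin{prop}\label{prop:val}
Let $R$ be a local ring of $X$, and let $c\in R$ be a nonzero element such that $R_c$ is regular and $\Delta=0$ on $\Spec R_c$. Let $g\in R_c$ be nonzero. Suppose that
$$v(g)+A(v)>0$$
for every valuation $v$ over $R$, divisorial or not, with $v(c)>0$. Then $g\in\taub(X,\Delta)\otimes R$.
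\end{prop}
\begin{proof}
We have $\tau(R,\Delta)_c=R_c$. After replacing $c$ by a power, we may assume that $cg\in\tau(R,\Delta)$. Write $r\Gamma=\Div(h)$ on $\Spec R$ with $r\geq1$, and put
$$a_f=(g/L(f))^r/h$$
for each frame $f$.

\begin{cl}
Let $O$ be a valuation ring of $K$, of any rank, which contains $R$. Then either $1/c\in O$, or $a_f^n/c\in O$ for some frame $f$ and some $n\geq1$.
\end{cl}
\begin{proof}[Proof of Claim]
Suppose that $c$ is not a unit of $O$. Then $\mathfrak p=\sqrt{cO}$ and $\mathfrak q=\bigcap_nc^nO$ are prime ideals, and $\mathfrak q$ is the largest prime strictly contained in $\mathfrak p$. We must find $f$ with $a_f\in\mathfrak p$.

If $\mathfrak q=0$, then $O_{\mathfrak p}$ is the ring of a real valuation $v$ over $R$ with $v(c)>0$. By hypothesis, $v(a_f)>0$ for some $f$. This means that $a_f\in\mathfrak pO_{\mathfrak p}=\mathfrak p$.

If $\mathfrak q\neq0$, then $P=\mathfrak q\cap R$ is a nonzero prime which does not contain $c$. So $X$ is smooth at $P$. Taking coordinates at a general closed point of the corresponding subvariety, we find $f_1,\dots,f_d\in R_P$ such that $f_1\in PR_P$ and $df_1\wedge\dots\wedge df_d$ generates $\Omega^d_{R_P/k}$. As $\Gamma=\Div(\omega)$ on $\Spec R_P$, the element $a_f$ is a unit of $R_P$ times $(gf_1\cdots f_d)^r$. Therefore $a_f\in PR_P\subseteq\mathfrak qO_{\mathfrak q}=\mathfrak q\subseteq\mathfrak p$.
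\end{proof}

The space of valuation rings of $K$ containing $R$ is quasi-compact for the topology generated by the sets $\{O\mid z\in O\}$ \cite[Chapter VI, \S17]{ZS}. Hence there are finitely many elements $z_j=a_{f^{(j)}}^{n_j}/c$ such that every such $O$ contains $1/c$ or one of the $z_j$. Let $Y$ be a model on which every $z_j$ defines a morphism to $\mathbb P^1$.

Let $y\in Y$ lie over $\Spec R$, and choose a valuation ring $O$ dominating $\cO_{Y,y}$. By Lemma \ref{lem:mono}, $cg\in\tau(Y,\Delta_Y)_y$. If $1/c\in O$, then $c$ is a unit at $y$, so $g\in\tau(Y,\Delta_Y)_y$. Otherwise $z_j\in O$ for some $j$. Since $z_j$ or $1/z_j$ is regular at $y$, it follows that $z_j$ is regular at $y$. This says that
$$n_jr\bigl(\Div(g/L(f^{(j)}))-\pi^*\Gamma\bigr)\geq\Div(c)$$
near $y$, and Lemma \ref{lem:frame} gives $g\in\tau(Y,\Delta_Y)_y$ again. Thus $g$ is a section of $\tau(Y,\Delta_Y)$ on $Y\times_X\Spec R$, as required.
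\end{proof}

\section{Main Theorem}
The hypothesis of Proposition \ref{prop:val} involves all valuations, whereas multiplier ideals involve only the divisorial ones. In characteristic zero one passes between the two by retracting to a log resolution \cite{JM}. The following lemma takes the place of that retraction.

\begin{lem}\label{lem:approx}
Let $R$ be a ring of $X$, and $v$ a nontrivial valuation over $R$ with $A_\omega(v)<\infty$. Let $\Sigma\subset K^\times$ be a finite set and $\epsilon>0$. Then there is a divisorial valuation $w$ over $R$ such that
$$A_\omega(w)<A_\omega(v)+\epsilon\qquad\text{and}\qquad|w(s)-v(s)|<\epsilon\quad\text{for all }s\in\Sigma.$$
\end{lem}
\begin{proof}
After rescaling, we may assume that $v(c)=1$ for some $c\in R$. Let $\delta>0$ satisfy $(1+3pd^2)\delta<\epsilon$, and put $\eta=pd\delta$. Choose a frame $f$ with
$$-v(L(f))\geq A_\omega(v)-\delta.$$
Write $R$ as a localization of a finitely generated $k$-algebra $R_0$. We enlarge $\Sigma$ so that it contains $c$, $L(f)$ and a set of generators of $R_0$. The proof has five steps.

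(Step 1) Let $\theta_i=f_i\,\partial/\partial f_i$. If $y\in K$ and $\theta_iy\neq0$, then replacing $f_i$ by $y$ gives a frame $f'$ with $L(f')=(\theta_iy/y)L(f)$. Since $-v(L(f'))\leq A_\omega(v)$, we get
\begin{equation}\label{eq:theta}
v(\theta_iy)\geq v(y)-\delta\qquad\text{for all }y\in K.
\end{equation}

(Step 2) The projection of $K=\bigoplus_{0\leq\alpha_i<p}K^pf^\alpha$ onto $K^pf^\alpha$ is the operator $\prod_i\bigl(1-(\theta_i-\alpha_i)^{p-1}\bigr)$. By \eqref{eq:theta}, it lowers $v$ by at most $d(p-1)\delta$. It follows that if $y=\sum_{0\leq\alpha_i<q}y_\alpha^qf^\alpha$, then
\begin{equation}\label{eq:components}
v(y_\alpha^qf^\alpha)\geq v(y)-d(q-1)\delta.
\end{equation}
Indeed, to pass from $q$ to $pq$ we first decompose $y$ over $K^p$ and then decompose the $p$-th roots of its coefficients over $K^q$. The total loss is at most $d(p-1)\delta+pd(q-1)\delta=d(pq-1)\delta$.

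As $K$ is finite and separable over $k(f)$, there is a unique $k$-algebra homomorphism
$$T:K\to K[[t_1,\dots,t_d]],\qquad T(f_i)=f_i(1+t_i),$$
such that $T(y)$ has constant term $y$. For $y\neq0$ write $T(y)/y=\sum_\beta y_{[\beta]}t^\beta$. We have $T(y^q)\equiv y^q$ modulo $(t_1^q,\dots,t_d^q)$. So for $q>|\beta|$, the coefficient of $t^\beta$ in $T(y)$ is $\sum_\alpha\binom\alpha\beta y_\alpha^qf^\alpha$. If $\beta\neq0$, we can take $q\leq p|\beta|$, and \eqref{eq:components} gives
\begin{equation}\label{eq:taylor}
v(y_{[\beta]})\geq-\eta|\beta|\qquad\text{for all }y\in K^\times\text{ and all }\beta.
\end{equation}

(Step 3) We show that there are a finite set $\Sigma'\subset K^\times$ and $\delta'>0$ with the following property: every valuation $u$ with $|u-v|<\delta'$ on $\Sigma'$ satisfies
\begin{equation}\label{eq:nearby}
u(s_{[\beta]})\geq-2\eta|\beta|\qquad\text{for all }s\in\Sigma\text{ and all }\beta.
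\end{equation}
It is enough to treat one element $s$. For a valuation $u$ and a series $G=\sum G_\beta t^\beta$, put
$$u^\sharp(G)=\inf_\beta\bigl(u(G_\beta)+2\eta|\beta|\bigr).$$
Let $S=T(s)/s$. We have to ensure that $u^\sharp(S)\geq0$.

Choose a polynomial $Q\in k[X_1,\dots,X_d,Z]$ with $Q(f,s)=0$ and $b:=\frac{\partial Q}{\partial Z}(f,s)\neq0$, and put
$$P(t,Z)=\frac{Q\bigl(f_1(1+t_1),\dots,f_d(1+t_d),sZ\bigr)}{sb}\in K[t,Z].$$
Then $P(t,S)=0$ and $\frac{\partial P}{\partial Z}(t,S)=T(b)/b$. Take $M>0$ such that $v>-M$ on all coefficients of $P$, and an integer $N$ with $\eta N>2M$. Let $S_N$ be the part of $S$ of degree less than $N$, and write
$$P(t,S_N+Z)=\sum_jP_jZ^j,\qquad P_j\in K[t].$$
By \eqref{eq:taylor},
$$v^\sharp(S-1)\geq\eta,\qquad v^\sharp(T(b)/b-1)\geq\eta,\qquad v^\sharp(S-S_N)\geq\eta N.$$
Hence $v^\sharp$ is at least $\eta N-M>M$ on both $P_0-P(t,S)$ and $P_1-\frac{\partial P}{\partial Z}(t,S)$. So $u=v$ satisfies
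\begin{equation}\label{eq:finite}
\begin{gathered}
u^\sharp(S_N-1)>0,\qquad u^\sharp(P_0)>M,\\
u^\sharp(P_1-1)>0,\qquad u^\sharp(P_j)>-M\quad(j\geq2).
\end{gathered}
\end{equation}
All the series in \eqref{eq:finite} are polynomials. These are therefore strict inequalities on the values of finitely many elements of $K$, and they hold for every $u$ which is close enough to $v$ on those elements.

Suppose that $u$ satisfies \eqref{eq:finite}. The series $W=S-S_N$ satisfies
$$W=-P_0+(1-P_1)W-\sum_{j\geq2}P_jW^j.$$
Neither $W$ nor $1-P_1$ has a constant term. Hence the terms of degree $n$ on the right involve only terms of $W$ of degree less than $n$. Since $-M+jM\geq M$ for $j\geq2$, induction on $n$ gives $u^\sharp(W)\geq M$. Thus $u^\sharp(S)\geq0$.

(Step 4) We may assume that $\Sigma\subseteq\Sigma'$ and $\delta'\leq\delta$. We construct a divisorial valuation $u$ over $R$ with $u(c)=1$ and $|u-v|<\delta'$ on $\Sigma'$.

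Take an integer $n>1/\delta'$, and put $m_y=\lfloor n\,v(y)\rfloor$ for $y\in\Sigma'$. Let $B$ be the normalization of
$$R\bigl[\,y^n/c^{m_y},\ c^{m_y+1}/y^n\mid y\in\Sigma'\,\bigr].$$
It is essentially of finite type over $k$, and $v\geq0$ on $B$. So $c$ is not a unit of $B$, and it lies in a prime of height one. Let $u$ be the corresponding divisorial valuation, normalized by $u(c)=1$. Then $m_y\leq n\,u(y)\leq m_y+1$ for $y\in\Sigma'$, as required.

(Step 5) We have no bound on $A_\omega(u)$, so we replace $u$ by the Gauss valuation of a polydisc around it. Choose a rational number $\rho$ with $2\eta<\rho<3\eta$. Let $K'$ be a finite extension of $K$ containing $\varpi=c^\rho$, and extend $u$ to $K'$. Let $\widehat K$ be the completion of $K'$. Let $\widehat K\langle z\rangle$ be the ring of power series in $z_1,\dots,z_d$ whose coefficients tend to zero, $\mathcal K$ its fraction field, and $\tilde u$ the Gauss valuation on $\mathcal K$.

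Substitute $t_i=\varpi z_i$. By \eqref{eq:nearby}, for every $s\in\Sigma$ we have
$$T(s)\in\widehat K\langle z\rangle\qquad\text{and}\qquad\tilde u\bigl(T(s)/s-1\bigr)>0.$$
Since $\Sigma$ contains generators of $R_0$, the map $T$ embeds $K$ in $\mathcal K$. Put $w=\tilde u\circ T$. Then $w=u$ on $\Sigma$. Moreover $\tilde u(T(y)-y)>0$ for all $y\in R_0$, because this holds for the generators. So $w$ is nonnegative on $R_0$ and has the same center there as $u$. Hence $w$ is a valuation over $R$.

Next we check that $w$ is divisorial. The compositum $F$ of $K'(z)$ and $T(K)$ in $\mathcal K$ is finite over $K'(z)$, since $T(f_i)\in K'(z)$. Thus $F$ has transcendence degree $2d$ over $k$, and the discrete valuation $\tilde u|_F$ has a residue field of transcendence degree $2d-1$. This residue field has transcendence degree at most $\mathrm{tr.deg}(F/T(K))=d$ over that of $w$. So the residue field of $w$ has transcendence degree at least $d-1$. As $w(c)=1$, the valuation $w$ is nontrivial, and hence divisorial.

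Finally, we have
$$T(\theta_iy)=(1+\varpi z_i)\,\varpi^{-1}\frac{\partial T(y)}{\partial z_i}\qquad(y\in K),$$
because both sides are derivations along $T$ which agree on $f_1,\dots,f_d$. The operator $\partial/\partial z_i$ does not lower $\tilde u$ on $\widehat K\langle z\rangle$, nor, by the quotient rule, on $\mathcal K$. Therefore $w(\theta_iy/y)\geq-\rho$ for all $y\in K^\times$. For any frame $f'$ we have $L(f')=\det(\theta_if'_j/f'_j)\,L(f)$. It follows that
$$A_\omega(w)\leq-u(L(f))+d\rho<-v(L(f))+\delta+3d\eta<A_\omega(v)+\epsilon.\qedhere$$
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $X$ be a normal variety over an algebraically closed field of characteristic $p>0$, and $\Delta$ a $\mQ$-Weil divisor such that $K_X+\Delta$ is $\mQ$-Cartier. There is a model $\pi:Y\to X$ such that
$$\pi_*\tau(Y,\Delta_Y)\otimes R=\cJ_+(R,\Delta)$$
for every ring $R$ of $X$. The same holds for every model dominating $Y$.
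\end{thm}
\begin{proof}
Choose $Y$ with $\pi_*\tau(Y,\Delta_Y)=\taub(X,\Delta)$. By Lemma \ref{lem:mono}, every higher model has the same property. By Proposition \ref{prop:easy}, it remains to show that each nonzero $g\in\cJ_+(R,\Delta)$ lies in $\taub(X,\Delta)\otimes R$.

Choose a nonzero $c\in R$ such that $R_c$ is regular and $\Delta=0$ on $\Spec R_c$. Then $g\in R_c$, and there is $\epsilon>0$ such that
\begin{equation}\label{eq:margin}
w(g)+A(w)\geq\epsilon\,w(c)\qquad\text{for all divisorial $w$ over }R.
\end{equation}
These are the only properties of $g$ that we use. They are preserved under localization, so we may assume that $R$ is local. Write $r\Gamma=\Div(h)$ on $\Spec R$.

Suppose that $v$ is a valuation over $R$ with $v(c)>0$ and $v(g)+A(v)\leq0$. Then $A_\omega(v)$ is finite, and
$$v(g)+A_\omega(v)-\tfrac1rv(h)<\epsilon\,v(c).$$
By Lemma \ref{lem:approx} with $\Sigma=\{g,h,c\}$, some divisorial valuation over $R$ satisfies the same strict inequality. This contradicts \eqref{eq:margin}. Hence no such $v$ exists, and the assertion follows from Proposition \ref{prop:val}.
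\end{proof}

\begin{rem}\label{rem:onec}
The proof shows that a single perturbation suffices. If $c\neq0$, $R_c$ is regular and $\Delta=0$ on $\Spec R_c$, then
$$\cJ_+(R,\Delta)=\bigcup_{\epsilon\in\mQ_{>0}}\cJ(R,\Delta+\epsilon\Div(c)).$$
Thus $c$ plays the role of a test element. Note also that $\Delta=-K_X$ is allowed. In that case the theorem describes the perturbed Grauert--Riemenschneider sheaf of an arbitrary normal variety.
\end{rem}

\begin{cor}\label{cor:klt}
The pair $(X,\Delta)$ is uniformly klt if and only if $(Y,\Delta_Y)$ is sub-strongly F-regular for some model $Y$. The set of points $x\in X$ such that $(\cO_{X,x},\Delta)$ is uniformly klt is open.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, the set in question is the locus where $1$ belongs to the coherent sheaf $\taub(X,\Delta)$. This locus is open. It is all of $X$ if and only if $1$ is a global section of $\tau(Y,\Delta_Y)$ for some $Y$.
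\end{proof}

Let $D$ be an effective $\mQ$-Cartier divisor passing through a point $x\in X$. The log canonical threshold $\lct_x(X,\Delta;D)$ is the infimum of $A(v)/v(D)$ over the divisorial valuations $v$ over $\cO_{X,x}$ with $v(D)>0$.

\begin{cor}\label{cor:lct}
Suppose that $(\cO_{X,x},\Delta)$ is uniformly klt, as is the case when $X$ is smooth and $\Delta=0$. Then $\lct_x(X,\Delta;D)$ is the supremum of the $t\in\mQ_{\geq0}$ for which there is a model $\pi:Y\to X$ such that $(Y,\Delta_Y+t\pi^*D)$ is sub-strongly F-regular over a neighborhood of $x$.
\end{cor}
\begin{proof}
Let $\lambda$ be the threshold. If $0\leq t<\lambda$, then
$$A(v)-t\,v(D)\geq(1-t/\lambda)A(v)$$
for all divisorial $v$ over $\cO_{X,x}$, so $(\cO_{X,x},\Delta+tD)$ is uniformly klt. If $t>\lambda$, this pair is not klt. Now apply Theorem \ref{thm:main}.
\end{proof}

Finally, we remove the perturbation for almost all exponents.

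\begin{cor}\label{cor:generic}
Let $D$ be an effective $\mQ$-Cartier divisor whose support contains the singular locus of $X$ and the support of $\Delta$. For $t\in\mR$, define $\cJ(R,\Delta+tD)$ by the inequalities $v(g)+A(v)>t\,v(D)$, as in Definition \ref{def:J}. Then for every $t$ outside a countable subset of $\mR$, there is a model $\pi:Y\to X$ such that
$$\cJ(R,\Delta+tD)=\pi_*\cO_Y\bigl(\lceil K_Y-\pi^*(K_X+\Delta+tD)\rceil\bigr)\otimes R$$
for all rings $R$ of $X$.
\end{cor}
\begin{proof}
For rational $s$, put $\mathcal I_s=\taub(X,\Delta+sD)$. By Theorem \ref{thm:main} and Remark \ref{rem:onec},
$$\mathcal I_{s'}\otimes R\subseteq\cJ(R,\Delta+tD)\subseteq\mathcal I_s\otimes R\qquad\text{whenever }s<t<s'.$$
By the ascending chain condition, each real number $t_0$ is the left endpoint of an open interval on which $\mathcal I_s$ is constant. Hence $\mathcal I_s$ is constant near $t$ for all but countably many $t$. For such $t$, the modules $\cJ(R,\Delta+tD)$ are the sections and stalks of a coherent sheaf $\mathcal I$.

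For a model $Y$, let $\mathcal G_Y$ be the direct image in the statement. These coherent sheaves contain $\mathcal I$ and decrease as $Y$ grows, and $\bigcap_Y(\mathcal G_Y)_x=\mathcal I_x$ for every $x\in X$. If $x$ is a generic point of the support of $\mathcal G_Y/\mathcal I$, then the stalk of this quotient at $x$ has finite length. It therefore becomes zero on a higher model. By Noetherian induction, $\mathcal G_Y=\mathcal I$ for some $Y$.
\end{proof}

\begin{thebibliography}{BST}
\bibitem[AA]{AA} R.~Ajit and D.~Apsley, \textit{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.
\bibitem[BST]{BST} M.~Blickle, K.~Schwede and K.~Tucker, \textit{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015), 61--109.
\bibitem[BK]{BK} M.~Brion and S.~Kumar, \textit{Frobenius splitting methods in geometry and representation theory}, Progress in Math. \textbf{231}, Birkh\"auser, 2005.
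\bibitem[Ca]{Ca} E.~Canton, \textit{Berkovich log discrepancies in positive characteristic}, Pure Appl. Math. Q. \textbf{16} (2020).
\bibitem[DR]{DR} B.~Dwork and P.~Robba, \textit{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. \textbf{256} (1979), 199--213.
\bibitem[Ha]{Ha} N.~Hara, \textit{Geometric interpretation of tight closure and test ideals}, Trans. Amer. Math. Soc. \textbf{353} (2001), 1885--1906.
\bibitem[HW]{HW} N.~Hara and K.-i.~Watanabe, \textit{F-regular and F-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.
\bibitem[JM]{JM} M.~Jonsson and M.~Musta\c{t}\u{a}, \textit{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.
\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \textit{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
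\bibitem[Sc]{Sc} K.~Schwede, \textit{Centers of $F$-purity}, Math. Z. \textbf{265} (2010), 687--714.
\bibitem[ST]{ST} K.~Schwede and K.~Tucker, \textit{A survey of test ideals}, Progress in commutative algebra 2, de Gruyter, 2012, 39--99.
\bibitem[Sm]{Sm} K.~E.~Smith, \textit{The multiplier ideal is a universal test ideal}, Comm. Algebra \textbf{28} (2000), 5915--5929.
\bibitem[Ta]{Ta} S.~Takagi, \textit{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. \textbf{13} (2004), 393--415.
\bibitem[Te]{Te} M.~Temkin, \textit{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Springer, 2016, 195--285.
\bibitem[ZS]{ZS} O.~Zariski and P.~Samuel, \textit{Commutative algebra}, Vol.~II, Van Nostrand, 1960.
\end{thebibliography}

\end{document}
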